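\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[teo]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\bn}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\ngl}{\mathrm{neg}}
\newcommand{\qed}{\hspace*{\fill}\rule{1ex}{1.4ex}\medskip}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title{Self-avoiding polygons and polymer networks on $\Z^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider strictly self-avoiding polygons on $\Z^4$ whose steps lie in a large box. We show that the number of $n$-step polygons is asymptotic to a constant times $\mu^n n^{-3}(\log n)^{-1/2}$, and that hyperscaling holds with a universal amplitude. More generally, we find the asymptotic number of self-avoiding networks of any fixed topology. This proves Duplantier's formula for the spread-out model in the upper critical dimension. The proof is an induction on the memory of the interaction. It is closed by a self-averaging estimate modelled on that of G\"artner and Sun for the collision local time of planar random walks.
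\end{abstract}

\section{Introduction}

By a theorem of Hammersley \cite{H61}, self-avoiding polygons are as numerous as self-avoiding walks on the exponential scale. We study the subexponential correction in dimension four. Let $\cN=\{x\in\Z^4:0<\|x\|_\infty\le R\}$. Let $c_n$ be the number of $n$-step self-avoiding walks from the origin with steps in $\cN$, let $r_n^2$ be their mean square end-to-end distance, and let $\mu=\lim c_n^{1/n}$. Let $p_n$ be the number of unrooted, unoriented $n$-step self-avoiding polygons, up to translation. For large $R$ this is the usual spread-out model \cite{MS93}.

The hyperscaling hypothesis says that in dimension $d$ the quantity $np_n\mu^{-n}$ behaves like $r_n^{-d}$. For $d=4$ both are predicted to carry logarithmic factors; see \cite{D86a,MS93}. Our first result confirms this.

\begin{teo}\label{T:poly}{\bf [Polygons and hyperscaling]}
If $R$ is sufficiently large, there is $D_*\in(0,\infty)$ such that, as $n\to\infty$,
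\[
p_n\ \sim\ \frac{\mu^n}{32\pi^2D_*^2\,n^3(\log n)^{1/2}}\ \sim\ \frac{2}{\pi^2}\,\frac{\mu^n}{n\,r_n^4}.
\]
\end{teo}

A polygon is the simplest polymer network with a cycle. In general, let $\cG$ be a finite connected graph with at least one edge, with loops and multiple edges allowed. Let $q_v$ be the degree of the vertex $v$, and let $g$ be the number of independent cycles. Given $\bn=(n_e)$, replace each edge $e$ by a path of $n_e$ edges. Let $c_\cG(\bn)$ count, up to translation, the injective maps of the subdivided graph into $\Z^4$ under which neighbours differ by an element of $\cN$. Put
\[
|\bn|=\sum_e n_e,\qquad \Psi_\cG(\bn)=\sum_{T\text{ spanning tree of }\cG}\ \prod_{e\notin T}n_e .
\]
Duplantier \cite{D86b,D89} predicted that the anomalous part of $c_\cG(\bn)$ is a product, with one factor for each cycle and one for each vertex, the latter depending only on the degree. In dimension four these factors should be powers of $\log n$.

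\begin{teo}\label{T:net}{\bf [Duplantier's formula]}
Let $\Delta\ge2$ and $R\ge R_0(\Delta)$. There are $D_*,B_1,\dots,B_\Delta\in(0,\infty)$, with $B_2=1$, such that the following holds for every $\cG$ with degrees at most $\Delta$. If $n\to\infty$ and $n_e/n\to\alpha_e\in(0,\infty)$ for each $e$, then
\begin{equation}\label{main}
c_\cG(\bn)\ \sim\ \frac{\mu^{|\bn|}}{(4\pi D_*)^{2g}\,\Psi_\cG(\bn)^2\,(\log n)^{g/2}}\ \prod_v B_{q_v}(\log n)^{q_v(2-q_v)/8}.
\end{equation}
Moreover, choose a network uniformly, with one vertex of $\cG$ pinned at the origin. Then the positions of the vertices of $\cG$, divided by $(2D_*n)^{1/2}(\log n)^{1/8}$, converge in law to the Gaussian vector with density proportional to $\exp\{-\sum_{e=\{v,v'\}}|x_v-x_{v'}|^2/(2\alpha_e)\}$.
\end{teo}

\noindent{\bf Remark.} The power of $\log n$ is $q(3-q)/8$ for a star with $q$ arms, $-3/4$ for a tadpole, $-7/4$ for a theta graph and $-2$ for a figure eight. Vertices of degree two may be inserted anywhere, so the finite-dimensional distributions of a polygon converge to those of a Brownian loop. Our subject is closed and branched polymers. The open chain is needed along the way, and we derive what we use about it.

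\medskip
Concatenation arguments improve the bound $p_n\le C\mu^n$ by a power of $n$ (Madras \cite{M95}), but not by the predicted one. For spread-out models with $d>4$, the lace expansion gives an upper bound on $p_n$ of the predicted order \cite[Ch.~6]{MS93}. It also gives Gaussian behaviour for tree-shaped networks with fixed lengths \cite{HS03}, and for critical generating functions of general networks \cite{HJSS04}. These arguments do not extend to $d=4$.

In dimension four, Bauerschmidt, Brydges and Slade \cite{BBS15} obtained the logarithmic correction to the susceptibility of the continuous-time weakly self-avoiding walk. Brydges and Imbrie \cite{BI03} had treated the end-to-end distance on a hierarchical lattice. The work closest to Theorem \ref{T:net} is that of Slade and Tomberg \cite{ST16}. They found the logarithmic exponents of star and watermelon networks for the model of \cite{BBS15}, with the lengths integrated out. Theorem \ref{T:net} concerns strict self-avoidance, prescribed lengths and arbitrary topology. Its proof uses neither the lace expansion nor a functional integral.

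Our starting point is an idea of G\"artner and Sun \cite{GS}. They showed that the collision local time of two planar walks has the same limit law when one walk is frozen. The reason is that its conditional moments self-average, which they proved by a martingale decomposition along the frozen walk. Two paths $\eta,\eta'$ in $\Z^4$ are marginal in the same way, and we apply the idea to their excluded volume
\[
V(\eta,\eta')=\#\{x\in\Z^4:\ \eta\cap(\eta'+x)\ne\emptyset\}.
\]
Lemma \ref{L:self} shows that $V$ is of the order of its mean in $L^4$. As a result, each further intersection in a network costs a factor of about $1/\log n$, even if it involves a stretch that has already been used. A first moment count of intersections would give only $(\log n)^{-1/2}$, which is too weak to close our induction.

Several other ingredients have a history. Walks with finite memory were used by Kesten \cite{K64}, and induction on the memory by Brydges and Spencer \cite{BS85}. Following the size and the excluded volume of longer and longer subchains is de Gennes' heuristic decimation along the chain \cite[Ch.~XI]{dG79}. Counting intersections by the first one, which leads to (\ref{u}), goes back to Lawler's work on simple random walks \cite{L91}.

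We need $R$ large to start the induction, so we leave the following unresolved.

\head{Open Problem:} Prove Theorem \ref{T:poly} for nearest-neighbour polygons, for even $n$ and with an extra factor $2$ for parity.

\section{Preliminary Lemmas}

We first define the finite memory model and the induction hypothesis. We then state five consequences of the hypothesis, and prove them. Until the last part of Section \ref{S3}, constants $c,C$ and those in $O(\cdot)$ depend only on $\Delta$.

\head{Scales.} Let $2D_0\asymp R^2$ be the variance of one coordinate of a uniform step in $\cN$. Put $c_*=(\log2)/(16\pi^2)$ and $\eps_0=c_*D_0^{-2}$. Let $L(\eps)$ be the least power of two that is at least $\eps^{-1/10000}$, and let $\tau_0=L(\eps_0)^{41}$. A {\em scale} is a power of two $\tau\ge L(\eps_0)^{1/2}$. Set
\[
\eps_\tau=\big(\eps_0^{-1}+4\log_2^+(\tau/\tau_0)\big)^{-1},\qquad L_\tau=L(\eps_\tau).
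\]

\head{Finite memory.} Let $\Gamma$ be a graph with $|\Gamma|$ edges and girth greater than $2\tau$. We call its vertices {\em nodes}. Give its edges independent uniform steps in $\cN$. For $\tau\ge\tau_0$, let $w_\tau$ be the indicator that the steps have nonzero signed sum along every geodesic of length between $1$ and $\tau$. For $\tau<\tau_0$ we impose no constraint, and $w_\tau\equiv1$. Let $\P_{\tau,\Gamma}$ be the law of the steps given $w_\tau=1$. On a tree, $X_s$ denotes the position of the node $s$.

A {\em star} always has at most $\Delta$ arms, of any lengths. A path is a star with one arm, and we write $n$ for the path with $n$ edges. Let $\nu_\tau=-\lim n^{-1}\log\E[w_\tau]$ along paths. The {\em weight} of a step configuration on $\Gamma$ is $(e^{\nu_\tau}/|\cN|)^{|\Gamma|}w_\tau$. Let $z_\tau(\Gamma)$ be the total weight, and let $z_\tau(n,x)$ be the weight of $n$-step paths with displacement $x$. By submultiplicativity, $z_\tau(n)\ge1$.

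A {\em word} is a finite sequence of steps. For a concatenation we have $w_\tau(ab)=w_\tau(a)w_\tau(b)f_b(a)$, where the indicator $f_b(a)$ imposes the constraints that involve letters of both words. Let $\cB_\tau$ be the finite-dimensional space of functions of a word that depend only on its last $\tau$ letters, with the supremum norm. Define
\[
T_\tau(k)f(a)=\frac{e^{\nu_\tau}}{|\cN|}\sum_{x\in\cN}f_x(a)\,e^{ik\cdot x}f(ax),\qquad k\in\mathbb C^4.
\]
Then $\|T_\tau(0)^n\|=T_\tau(0)^n1(\emptyset)=z_\tau(n)$.

\head{Regular scales.} A scale $\tau$ is {\em regular} if (R1)--(R5) below hold with $\eps=\eps_\tau$ and $L=L_\tau$.
\begin{itemize}
\item[(R1)] There is $D_\tau>0$ with the following properties. On the complex ball $|k|\le\kappa_\tau:=(D_\tau\tau)^{-1/2}$, the operator $T_\tau(k)$ has an eigenvalue $e^{-\psi_\tau(k)}$ with a commuting rank one projection $\Pi_\tau(k)$. Both are analytic, and
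\[
\|\Pi_\tau(k)\|\le\eps^{-3},\qquad |\psi_\tau(k)-D_\tau\,k\cdot k|\le\tfrac12\tau D_\tau^2|k|^4 .
\]
For $n\ge\tau L^{1/2}$ we have $\|T_\tau(k)^n(1-\Pi_\tau(k))\|\le e^{-n/(4\tau)}$ on this ball, and $\|T_\tau(k)^n\|\le e^{-n/(4\tau)}$ for $k\in[-\pi,\pi]^4$ outside it.
\item[(R2)] $z_\tau(n)\le\eps^{-1}$ for all $n$, and $z_\tau(\tau,x)\le\eps^{-2}(D_\tau\tau)^{-2}$ for all $x$.
\item[(R3)] If $\Gamma$ is a star with arms of length at most $\tau L^2$, then $\P_{\tau,\Gamma}(X\text{ is not injective})\le\eps^{9/10}$.
\item[(R4)] Take two independent stars with memory $\tau$, and in each a segment of an arm, of length at most $\tau$. The images $\eta,\eta'$ of the segments satisfy $\|V(\eta,\eta')\|_4\le L\eps(D_\tau\tau)^2$.
\end{itemize}
By (R1), $z_\tau(\Gamma)$ has a limit $A^{(q)}_\tau$ when all $q$ arms of a star become long. We write $A_\tau=A^{(1)}_\tau=A^{(2)}_\tau\ge1$. Also by (R1), the steps in the middle of a long path converge in law to a stationary sequence. Let $X,X'$ be independent two-sided walks with this law and $X_0=X'_0=0$. Let $H_\ell$ be the set of points of $[-\ell,\ell]^2\cap\Z^2$ that precede $(0,0)$ lexicographically. Put
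\begin{equation}\label{u}
u_\tau(\ell)=\P\big(X_s\ne X'_t\text{ for all }(s,t)\in H_\ell\big),\qquad \lambda_\tau=c_*u_\tau(\tau)/D_\tau^2 .
\end{equation}
\begin{itemize}
\item[(R5)] $\lambda_\tau\le2\eps$, $D_\tau\ge D_0/2$, $A_\tau\le\eps^{-1/2}$, and $A_\tau^{(q)}\ge\eps^{\Delta^2}$ for $q\le\Delta$.
\end{itemize}

For the rest of this section, fix a regular scale $\sigma$ and $L\in\{L_\sigma,2L_\sigma\}$. We drop the subscript $\sigma$ from $\eps,D,A,z,T,\Pi,\psi,\kappa,\P$, and put
\[
m=\sigma L,\qquad M=20m,\qquad u=u_\sigma(M)\le C\eps D^2 .
\]
A quantity is {\em negligible}, written $\ngl$, if it is $O_p(\eps^p)$ for every $p$. For example, $\eps^{-C}e^{-cL}$ is negligible.

A {\em decomposition} of $\Gamma$ consists of a bounded number of paths of length at least $m$, called {\em gaps}, at distance at least $\sigma$ from each other and from all branch points. Removing their edges and inner nodes leaves the {\em pieces}. A piece may be a single leaf. The total weight of the configurations with given steps on the pieces, and given displacements $x_i$ across the gaps, is
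\begin{equation}\label{fact}
\prod(\text{weights of the pieces})\ \prod_iK_i(x_i),\qquad\text{where}\quad \widehat K_i(k)=T(k)^{l_i}f_b(a).
\end{equation}
Here $l_i$ is the length of the gap, and $a,b$ are the words, of length at most $\sigma$, just before and just after it. We write $Z_i=\widehat K_i(0)\le\eps^{-1}$.

\begin{lem}\label{L:dec}{\bf [Decoupling]}
Let $h=\Pi(0)1$, and let $a'$ be $b$ traversed backwards. Every gap satisfies
\begin{equation}\label{Z}
Z=h(a)h(a')/A+\ngl .
\end{equation}
If $\Gamma$ is a star, then $\eps^C\le z(\Gamma)\le\eps^{-C}$, and $z(\Gamma)=A^{(q)}+\ngl$ when all $q$ arms have length at least $2m$. Up to negligible errors in total variation, the pieces of a decomposition are independent. Up to such errors, the law of a piece is unchanged if an adjacent gap, with everything behind it, is replaced by a dangling path of any length at least $m$.
\end{lem}

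\begin{lem}\label{L:disp}{\bf [Displacements]}
For $r\ge m/2$ and real $|y|\le\kappa$,
\begin{equation}\label{exp}
z(r)\,\E_r[e^{y\cdot X_r}]\le2\eps^{-3}e^{2rD|y|^2}.
\end{equation}
The displacement along a given segment of length $r\ge m/2$ in a star exceeds $L\sqrt{Dr}$ only on a set of negligible weight and probability. This set contributes $Dr\cdot\ngl$ to its second moment. Finally, there is $b_\sigma=O(L^2Dm)$ such that the first coordinate satisfies
\begin{equation}\label{second}
\E_n[(X_n^{(1)})^2]=2Dn+b_\sigma+D\sigma\cdot\ngl,\qquad n\ge m .
\end{equation}
\end{lem}

\noindent{\bf Remark.} These two lemmas use only (R1), (R2) and a lower bound $A^{(q)}\ge\eps^C$.

\begin{lem}\label{L:llt}{\bf [Local limit theorem across a gap]}
Let $m\le l\le\sigma L^{43}$, let $a$ be a word, and let $f\in\cB_\sigma$ satisfy $0\le f\le1$. Put $\widehat K(k)=T(k)^lf(a)$ and $Z=\widehat K(0)$. For real $|k|\le\kappa$,
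\begin{equation}\label{point}
\widehat K(k)=Ze^{-(l-m/2)\psi(k)}\big(1+O(1\wedge|k|L\sqrt{Dm})\big)+\ngl .
\end{equation}
Furthermore,
\begin{equation}\label{llt}
\int_{[-\pi,\pi]^4}\big|\widehat K(k)-Ze^{-lD|k|^2}\big|\,dk\le(Dl)^{-2}\Big(C\big(1\wedge L\sqrt{m/l}\big)Z+\ngl\Big).
\end{equation}
In particular, $\sup_xK(x)\le C(Dl)^{-2}(Z+\ngl)$.
\end{lem}

\begin{lem}\label{L:self}{\bf [Self-averaging]}
Let $L^2\le N\le L^{42}$. Let $\eta,\eta'$ be as in {\rm(R4)} with memory $\sigma$, but of length at most $Nm$. Then $\|V(\eta,\eta')\|_4\le C\eps(DNm)^2$.
\end{lem}

The last lemma concerns two systems, with all arms of length at most $\sigma L^{43}$. The first is one star, under $\P$. The second is a pair of paths, under the measure
\[
\Q=(Dm)^{-2}\sum_{x\in\Z^4}\big(\text{law of two independent paths, the second translated by }x\big).
\]
Partition the nodes into {\em cells}. A cell consists of between $m$ and $2m$ consecutive nodes of an arm, except that the central cell contains the centre and that many nodes of each arm. Shorter arms lie entirely in the central cell.

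A {\em contact} is a pair of distinct nodes with the same position. It is {\em mutual} if they lie on different paths of the second system. Two contacts are {\em close} if their nodes can be matched so that matched nodes are within graph distance $M$. They are {\em apart} if no node of one is within distance $M$ of a node of the other. The {\em lag} $l(s,t)$ of two nodes on the same star or path is their distance. In the second system we index each path by an interval containing a cell $J=\{0,\dots,m-1\}$, and we put $l(s,t)=|s|+|t|$ for nodes on different paths.

\begin{lem}\label{L:cont}{\bf [Contacts]}
\begin{itemize}
\item[\rm(a)] $\P(\text{there is a contact})\le\eps^{4/5}$.
\item[\rm(b)] The event that there are two contacts which are not close has probability at most $\eps^{3/2}$. The same bound holds under $\Q$ if one of them is required to be mutual.
\item[\rm(c)] Consider the event that there are three contacts, of which no two are close, at least one is mutual, and some two are apart. Its $\Q$-measure is at most $\eps^{9/4}$.
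\item[\rm(d)] Let $e$ be a pair of cells on which the lag is at least $l\ge10M$. Then
\begin{align*}
\P(\text{contact in }e)&\le CL\eps\,(m/l)^2,\\
\Q(\text{mutual contact in }J\times J,\text{ contact in }e)&\le C(L\eps)^2(m/l)^2 .
\end{align*}
\end{itemize}
\end{lem}

\head{Proof of Lemma \ref{L:dec}.} By (R1), $Z=\Pi(0)f_b(a)+\ngl$. Since $\Pi(0)$ has rank one,
\[
\Pi(0)f_b(a)\cdot\Pi(0)1(\emptyset)=\Pi(0)1(a)\cdot\Pi(0)f_b(\emptyset).
\]
Here $\Pi(0)1(\emptyset)=A$. Reversing time gives $\Pi(0)f_b(\emptyset)=\lim_lT(0)^lf_b(\emptyset)=h(a')$. This proves (\ref{Z}).

Dropping the constraints between different arms gives $z(\Gamma)\le\eps^{-\Delta}$. Prolonging the arms and dropping the constraints across their old tips gives $A^{(q)}\le\eps^{-q}z(\Gamma)$, which is the lower bound.

Now sum (\ref{fact}) over the $x_i$ and insert (\ref{Z}). Each piece has total weight at most $\eps^{-\Delta}$, so the errors remain negligible after summation over the pieces and division by $z(\Gamma)$. The main term is a product with one factor for each piece, and that factor does not depend on the lengths of the adjacent gaps or on what lies behind them. The remaining assertions follow. \qed

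\head{Proof of Lemma \ref{L:disp}.} By (R1), on the complex ball $|k|\le\kappa$,
\[
z(n)\E_n[e^{ik\cdot X_n}]=\Pi(k)1(\emptyset)\,e^{-n\psi(k)}+O(e^{-n/(4\sigma)}),\qquad n\ge m/2 .
\]
Taking $k=-iy$ gives (\ref{exp}). Dropping the constraints across the ends of a segment costs at most a factor $\eps^{-C}$. Hence (\ref{exp}) with $|y|=(Dr)^{-1/2}$ bounds the weight of displacements larger than $t\sqrt{Dr}$ by $\eps^{-C}e^{-ct}$.

Differentiating twice at $k=0$, with Cauchy's estimate for the error, gives (\ref{second}) for some $b_\sigma$. The case $n=m$ and the tail bound show that $b_\sigma=O(L^2Dm)$. \qed

\head{Proof of Lemma \ref{L:llt}.} For real $|k|\le\kappa$ we have $\operatorname{Re}\psi(k)\ge D|k|^2/2$, and (R1) gives
\[
T(k)^l=e^{-(l-m/2)\psi(k)}\,T(k)^{m/2}+\ngl .
\]
Also $T(0)^{m/2}f(a)=Z+\ngl$. By the tail bound, $T(k)^{m/2}f(a)$ differs from this by at most $(2\wedge|k|L\sqrt{Dm})Z+\ngl$. This proves (\ref{point}). Since
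\[
|e^{-(l-m/2)\psi(k)}-e^{-lD|k|^2}|\le C\big(mD|k|^2+l\sigma D^2|k|^4\big)e^{-lD|k|^2/4}
\]
and $\kappa^4\le L^{86}(Dl)^{-2}$, the ball contributes no more than the right side of (\ref{llt}). The Gaussian contributes $(Dl)^{-2}\ngl$ outside the ball.

It remains to integrate $|\widehat K|$ outside the ball. Split the $l$ steps into five words of lengths $\sigma,\sigma,l-4\sigma,\sigma,\sigma$, and fix the second and the fourth. The sum over the other three then factorises. The middle factor is at most $\|T(k)^{l-4\sigma}\|\le e^{-L/8}$. After the weights of the two fixed words are taken out, each outer factor is the Fourier transform of a function between $0$ and $z(\sigma,\cdot)$. By Cauchy--Schwarz, Plancherel and (R2), the integral is at most
\[
Cz(\sigma)^2e^{-L/8}\sum_xz(\sigma,x)^2\le C\eps^{-5}e^{-L/8}(D\sigma)^{-2}=(Dl)^{-2}\ngl .
\]
This proves (\ref{llt}). \qed

\head{Proof of Lemma \ref{L:self}.} Cut $\eta$ and $\eta'$ into blocks $I_i$ and $I'_j$ of $m$ nodes, the last ones possibly shorter. Since $V$ is subadditive in each argument, (R4) gives
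\begin{equation}\label{Vcell}
\|V(I_i,I'_j)\|_4\le CL\eps(Dm)^2 .
\end{equation}
Call a block {\em inner} if it is at distance at least $2M$ from the ends of its segment. For inner blocks, let $Y_{ij}$ be the number of $(s,t)\in I_i\times I'_j$ such that the value $\eta_s-\eta'_t$ is not taken on $(s,t)+H_M$. Distinct pairs counted by $Y_{ij}$ have distinct values, so $Y_{ij}\le V(I_i,I'_j)$. Assigning each value to the lexicographically first pair that takes it, we get
\[
V(\eta,\eta')\le\sum_{i,j\text{ inner}}Y_{ij}+\sum_{\text{other }i,j}V(I_i,I'_j).
\]
The second sum has $O(N)$ terms. By Lemma \ref{L:dec}, $\E Y_{ij}=m^2(u+\ngl)\le C\eps(Dm)^2$.

Split the first sum according to the residues of $i$ and $j$ modulo $50$. The variable $Y_{ij}$ depends only on the steps within distance $M$ of its two blocks. In one residue class these enlarged blocks are more than $m$ apart. Applying Lemma \ref{L:dec} to one gap at a time, we may replace them by independent copies, with a negligible error.

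Now reveal the independent blocks one by one. There are $O(N)$ martingale differences. Each involves only the $O(N)$ terms $Y_{ij}$ that contain the revealed block, so by (\ref{Vcell}) its $L^4$ norm is at most $CNL\eps(Dm)^2$. By the inequalities of Burkholder and Minkowski, the centred sum has $L^4$ norm at most $CN^{3/2}L\eps(Dm)^2$. Altogether,
\[
\|V(\eta,\eta')\|_4\le C\eps(Dm)^2\,(N^2+LN^{3/2}+LN),
\]
and $N\ge L^2$ gives the claim. \qed

\head{Proof of Lemma \ref{L:cont}.} Fix the cells that contain the nodes of the contacts in question. There are at most six. Take as pieces the connected components of the union of these cells and the central cells, together with the remaining leaves. Each piece has diameter at most $M$.

Each contact either joins two pieces or is internal to one. Contacts that are not close give different pairs of pieces, or are internal to different pieces. In case (c) they cannot form a triangle, because two of them are apart. So the $i\le3$ joining contacts form a forest on the pieces, and the $j$ internal contacts lie in distinct pieces.

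Complete the forest to a spanning tree by adding gaps. This leaves out $i$ gaps in the first system and $i-1$ in the second. In (\ref{fact}), bound the kernels of the omitted gaps by their suprema, using Lemma \ref{L:llt}. The relative positions of the pieces along the spanning tree are then free summation variables. A gap of the tree sums to its $Z$, and a joining contact sums to the excluded volume of its two pieces. Counting the factor $(Dm)^{-2}$ in $\Q$, we obtain in both systems the bound
\[
C(Dm)^{-2i}\,\E\Big[\prod_{\text{joining}}V\prod_{\text{internal}}1\{\text{the piece has a contact}\}\Big]+\ngl .
\]
The error is negligible because $V\le Cm^2$, while the total weights, the $Z$'s and $1/z(\Gamma)$ are at most $\eps^{-C}$.

By Lemma \ref{L:dec} we may take the pieces to be independent, each with the law it has in a star with arms of length at most $2M$. By (R3), a piece has a contact with probability at most $\eps^{9/10}$. The bound (\ref{Vcell}) holds for pieces. H\"older's inequality therefore bounds the last display by
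\begin{equation}\label{forest}
C(L\eps)^i\,\eps^{\frac9{10}j(1-i/4)} .
\end{equation}
The power of $\eps$ is at least $0.9$ for one contact, at least $1.675$ for two, and at least $2.35$ for three with $i\ge1$. There are at most $CL^{42}$ cells, and $L^{255}\le C\eps^{-0.03}$. Summing over the cells proves (a), (b) and (c).

In (d), the contact in $e$ closes a cycle that contains a gap of length at least $cl$. We choose this gap as the omitted one, and gain the factor $C(m/l)^2$. \qed

\section{Proof of Theorems \ref{T:poly} and \ref{T:net}}\label{S3}

Most of the work lies in the following proposition.

\begin{prop}\label{P:flow}
If $R\ge R_0(\Delta)$, every scale is regular. For $\tau\ge\tau_0$ and $q\le\Delta$,
\begin{align}
\log\big(A^{(q)}_{2\tau}/A^{(q)}_\tau\big)&=\tfrac12q(3-q)\lambda_\tau+O(\eps_\tau/L_\tau),\label{fA}\\
\log\big(D_{2\tau}/D_\tau\big)&=\lambda_\tau+O(\eps_\tau/L_\tau),\label{fD}\\
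\lambda_{2\tau}&=\lambda_\tau-4\lambda_\tau^2+O(\eps_\tau^2/L_\tau).\label{fl}
\end{align}
\end{prop}

The argument has four parts. We first propagate (R1)--(R4), then derive the three recursions, and then solve them, which closes the induction. The last part counts networks.

To start, the scales $\tau<\tau_0$ are regular. Indeed, let $\hat p$ be the characteristic function of a step. Since $1+|\cN|\hat p$ is a product of Dirichlet kernels, we have, uniformly in $R$,
\[
\hat p(k)=1-D_0\,k\cdot k+O(D_0^2|k|^4)\ \text{ for complex }|k|\le1/R,\qquad |\hat p(k)|\le1-c(1\wedge R^2|k|^2)\ \text{ on }[-\pi,\pi]^4 .
\]
Together with $\int\hat p^2\le CR^{-4}$, this gives $\P(X_l=x)\le CR^{-4}l^{-2}$ for the free walk and $l\ge1$. Now (R1) holds with $D_\tau=D_0$ and $\Pi_\tau=\hat p^{-\tau}T_\tau^\tau$. A union bound gives (R3), since $\tau L^2\le L^{43}$. The bound $V\le(\tau+1)^2$ gives (R4). Conditions (R2) and (R5) are immediate.

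Now fix $\tau\ge\tau_0$, and suppose that the induction step has been carried out at $\tau_0,2\tau_0,\dots,\tau/2$. Put
\[
L=L_\tau,\qquad\sigma=\tau L^{-40},\qquad n_0=8\tau L,\qquad M_1=\tau L^{-6}.
\]
Then $\sigma$ is a regular scale, and we use the notation of Section 2 for it. We have $\eps_{2\tau}/\eps=1+o(1)$, where in the induction $o(1)$ refers to $R\to\infty$, uniformly in $\tau$. In particular $L\in\{L_\sigma,2L_\sigma\}$.

Let $\tau'$ be $\tau$ or $2\tau$, and let $G_{\tau'}$ be the event that no contact has lag at most $\tau'$. For a star,
\begin{equation}\label{cond}
\P_{\tau',\Gamma}=\P_\Gamma(\,\cdot\mid G_{\tau'}),\qquad z_{\tau'}(\Gamma)=e^{(\nu_{\tau'}-\nu_\sigma)|\Gamma|}\,z(\Gamma)\,\P_\Gamma(G_{\tau'}).
\end{equation}

\head{Part 1. Propagation of (R1)--(R4).} Let $k$ be either real or in the complex ball $|k|\le2(D\tau')^{-1/2}$. On $\cB_{\tau'}$ consider
\[
U=T(k)^{\tau'},\qquad U'=e^{(\nu_\sigma-\nu_{\tau'})\tau'}T_{\tau'}(k)^{\tau'},\qquad W=U-U' .
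\]
Each appends a block of $\tau'$ steps. The operator $W$ requires a loop of length at most $\tau'$ to end in that block.

We claim that a product of at most $39$ factors $U$ or $W$ has norm at most $2\eps^{-2}$, and at most $2\eps^{6/5}$ if $13$ of the factors are $W$. If the total length is $n$, the norm is at most $z(n)\E_n[\,|e^{ik\cdot X_n}|;\mathcal A]$. Here $\mathcal A$ is the event that such a loop ends in every $W$-block other than the initial block. Applying (\ref{exp}) to arbitrary fixed multiples of $\operatorname{Im}k$ shows that the set $\{|e^{ik\cdot X_n}|>\eps^{-1}\}$ contributes negligibly. So the norm is at most $\eps^{-2}\P_n(\mathcal A)+\ngl$. Each condition in $\mathcal A$ involves two consecutive blocks. Among twelve conditions we can choose four that are separated by whole blocks. Lemmas \ref{L:dec} and \ref{L:cont}(a) then give $\P_n(\mathcal A)\le\eps^{16/5}+\ngl$, and the claim follows.

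Put $\zeta=e^{-\tau'\psi(k)}$ if $|k|\le\kappa$, and $\zeta=0$ for the other $k\in[-\pi,\pi]^4$. Since $U$ maps $\cB_{\tau'}$ into $\cB_\sigma$, (R1) gives $U^3=\zeta U^2+\ngl$. If $|\omega|\ge e^{-6}$ and $|\omega-\zeta|\ge\eps^{1/20}$, multiplication by $\omega-U$ shows that
\[
S:=(\omega-U)^{-1}=\frac1\omega+\frac U{\omega^2}+\frac{U^2}{\omega^2(\omega-\zeta)}+\ngl .
\]
By the claim, $\|(SW)^{13}\|\le C\eps^{6/5-13/20}\le\frac12$, and $\|(SW)^rS\|\le C\eps^{-2-13/20}$ for $r\le12$. Hence, for these $\omega$ and $0\le t\le1$,
\begin{equation}\label{res}
\|(\omega-U+tW)^{-1}\|=\Big\|\sum_{r\ge0}(-tSW)^rS\Big\|\le\eps^{-3}.
\end{equation}

On the complex ball we have $e^{-5}\le|\zeta|\le e^5$, so the two excluded discs are disjoint. The spectral projection of $U-tW$ for the disc around $\zeta$ has rank one at $t=0$ by (R1). By continuity it has rank one at $t=1$. Call this last projection $\Pi_{\tau'}(k)$. It is analytic, it commutes with $T_{\tau'}(k)$, and its norm is at most $\eps^{-3}$.

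Let $e^{-\psi_{\tau'}(k)}$ be the eigenvalue of $T_{\tau'}(k)$ on its range. The nonnegative matrix $T_{\tau'}(0)$ has spectral radius $1$, so by Perron--Frobenius we can take $\psi_{\tau'}(0)=0$. The eigenvalue of $U'$ is within $\eps^{1/20}$ of $\zeta$. Therefore
\begin{equation}\label{nu}
0\le\nu_{\tau'}-\nu_\sigma\le C\eps^{1/20}/\tau,
\end{equation}
and $\tau'|\psi_{\tau'}(k)-D\,k\cdot k|\le CL^{-40}$ on the ball. The function $\psi_{\tau'}$ is invariant under the lattice symmetries. So Cauchy's estimates give
\begin{equation}\label{Dcrude}
\psi_{\tau'}(k)=D_{\tau'}\,k\cdot k+O(L^{-40}\tau D^2|k|^4),\qquad D_{\tau'}=D\big(1+O(L^{-40})\big).
\end{equation}

Integrating (\ref{res}) over $|\omega|=e^{-6}$ gives $\|U'^r(1-\Pi_{\tau'})\|\le\eps^{-3}e^{-6r}$ on the ball. For $k\in[-\pi,\pi]^4$ with $|k|\ge\kappa_{\tau'}$ we have $|\zeta|\le e^{-0.45}$, and the circle $|\omega|=e^{-0.4}$ gives $\|U'^r\|\le\eps^{-3}e^{-0.4r}$. A leftover power of $T_{\tau'}(k)$, of order between $\tau'$ and $2\tau'$, has norm at most $C\eps^{-3}$ by (\ref{exp}). Together with (\ref{nu}), this proves (R1) at $\tau'$.

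Next, (\ref{cond}) for the path of length $n_0$, with (\ref{nu}) and Lemma \ref{L:cont}(a), gives $A_{\tau'}=(1+o(1))A$. Thus $A_\rho\le2\eps^{-1/2}$ for all scales $\rho\le\tau'$. Summing (\ref{nu}) over the steps of the induction gives
\begin{equation}\label{nusum}
\nu_{\tau'}-\nu_\rho\le C\eps_\rho^{1/20}/\rho\quad(\tau_0\le\rho\le\tau'),\qquad\nu_{\tau'}\le C\eps_0^{1/20}/\tau_0 .
\end{equation}
Given $n$, let $\rho\in[\tau_0,\tau']$ be the largest scale with $\rho L_\rho\le n$. Either $\rho=\tau'$ or $n\le4\rho L_\rho$. In both cases
\[
z_{\tau'}(n)\le e^{n(\nu_{\tau'}-\nu_\rho)}z_\rho(n)\le2(A_\rho+1)\le\eps^{-1}.
\]
If there is no such $\rho$, then $z_{\tau'}(n)\le e^{n\nu_{\tau'}}\le2$. Also $z_{\tau'}(\tau',x)\le2z(\tau',x)\le C\eps^{-1}(D\tau)^{-2}$ by Lemma \ref{L:llt}. This proves (R2) at $\tau'$.

By (R1) and (R2), a star with $q$ arms of length $n_0$ has $z_{\tau'}(\Gamma)=A^{(q)}_{\tau'}+\ngl$. So (\ref{cond}) gives
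\begin{equation}\label{Acrude}
A^{(q)}_{\tau'}=(1+o(1))A^{(q)}_\sigma .
\end{equation}
Lemmas \ref{L:dec} and \ref{L:disp} are therefore available at scale $\tau'$.

For stars with arms of length at most $\sigma L^{43}$ we have $\P_{\tau',\Gamma}\le2\P_\Gamma$. Under $\P_{\tau',\Gamma}$ every contact has lag greater than $\tau$. By Lemma \ref{L:cont}(d), the probability in (R3) is at most $C(\tau L^2/m)^2L\eps(m/\tau)^2=CL^5\eps$, which suffices. For (R4), Lemma \ref{L:dec} at scale $\tau'$ lets us assume that all arms have length at most $C\tau L$. Lemma \ref{L:self} then gives $\|V\|_4\le C\eps(D\tau)^2$, which also suffices.

\head{Part 2. The recursions.} Put
\[
v=u/D^2,\qquad\lambda=c_*v\le2\eps,\qquad\varphi_l=(4\pi Dl)^{-2}.
\]
We first prove (\ref{fA}) and (\ref{fD}) with $\lambda$ in place of $\lambda_\tau$. The two are compared at the end of this part.

Write a pair of nodes as $(s,t)$, using coordinates along the arms or paths, with the arms in a fixed order and $s<t$ on a common arm. A contact $(s,t)$ is {\em leading} if there is no contact in $(s,t)+H_M$. We use three regions of pairs:
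\begin{itemize}
\item $\cR_0$: the pairs with lag in $(\tau,2\tau]$, in a star whose $q$ arms all have length $n\in\{n_0,2n_0\}$;
\item $\cR_1$: the mutual pairs in $H_{2\tau}\setminus H_\tau$, for two paths indexed by $[-n_0,n_0]$;
\item $\cR_2$: the pairs with lag in $(\tau,2\tau]$ that lie on one and the same of these two paths.
\end{itemize}
A pair of cells $e$ is {\em generic} for $\cR_i$ if all pairs within distance $M_1$ of $e$ belong to $\cR_i$, and both cells are at distance at least $M_1$ from the leaves and from the nodes with coordinate $0$. It is {\em marginal} if it is not generic but comes within distance $3M$ of $\cR_i$. There are $O(n_0M_1/m^2)$ marginal pairs, and $n_0M_1/\tau^2=8L^{-5}$. So Lemma \ref{L:cont}(d) gives
\begin{equation}\label{marg}
\begin{aligned}
\P(\text{contact in a marginal pair})&\le C\eps L^{-4},\\
\Q(\text{mutual contact in }J\times J,\text{ contact in a marginal pair})&\le C\eps^2L^{-3}.
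\end{aligned}
\end{equation}

Let $C(e)$ be the event that $e$ contains a leading contact. It contains at most one. Let $C_\ell$ be the event that some mutual contact $(s_0,t_0)\in J\times J$ has no mutual contact in $(s_0,t_0)+H_\ell$. For $\ell\ge M$ this contact is unique. Summing over its location gives $\Q(C_M)=v+\ngl$. We claim that for generic $e$,
\begin{align}
\P(C(e))&=\big(1+O(L^{-3})\big)\,u\sum_{(s,t)\in e}\varphi_{l(s,t)}+\ngl,\label{one}\\
\Q(C_M\cap C(e))&=\big(1+O(L^{-3})\big)\,vu\sum_{(s,t)\in e}\varphi_{l(s,t)}+\ngl .\label{two}
\end{align}

To see this, take as pieces the two cells of $e$, each enlarged by $M+m$ on both sides, and the leaves. In (\ref{one}) add the central cell. In (\ref{two}) add the two copies of $J$, enlarged in the same way. Sum over the location $(s,t)$ of the leading contact. In (\ref{two}) also sum over $(s_0,t_0)$, which fixes the translation in $\Q$.

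Given that $(s,t)$ is a contact, whether it is leading depends only on the steps in its two pieces. By Lemma \ref{L:dec} this condition has probability $u+\ngl$. The same holds for $(s_0,t_0)$, independently up to a negligible error.

The pair $(s,t)$ is a contact exactly when a signed sum of the displacements across one or two gaps equals a vector $y$ determined by the pieces. These gaps have lengths at least $M_1/2$, and total length $l(s,t)+O(M)$. Outside a set of negligible weight, $|y|\le CL\sqrt{Dm}$. By Fourier inversion and (\ref{llt}), the condition contributes the factor $\varphi_{l(s,t)}$ with relative error
\[
O\big(L\sqrt{m/M_1}\,(\tau/M_1)^2+L^2m/\tau\big)=O(L^{-3}).
\]
The additive errors are $(D\tau)^{-2}\ngl$ for each location, so their sum is negligible. This proves (\ref{one}) and (\ref{two}).

\medskip\noindent{\em Vertex amplitudes.} Let $F=G_\tau\setminus G_{2\tau}$ on the star. Suppose that any two contacts are close, and that no contact lies in a marginal pair. Then $F$ holds if and only if some contact lies in a generic pair. In that case all contacts do, and exactly one is leading. Thus $1_F=\sum_e1_{C(e)}$, the sum being over generic pairs. The sum is at most $1$ whenever any two contacts are close, and it is always at most $CL^{84}$. Lemma \ref{L:cont}(b) and (\ref{marg}) give
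\begin{equation}\label{count}
\E\Big|1_F-\sum_e1_{C(e)}\Big|\le C\eps L^{-4}.
\end{equation}
Counting the pairs with lag $l$, we get from (\ref{one})
\begin{equation}\label{PF}
\P(F)=u\sum_{\tau<l\le2\tau}\Big[q(n-l+1)+\binom q2(l-1)\Big]\varphi_l+O(\eps/L)=O(\eps L).
\end{equation}
On the other hand, (\ref{cond}) and Lemma \ref{L:dec} at scales $\tau$ and $2\tau$ give
\[
\log\frac{A^{(q)}_{2\tau}}{A^{(q)}_\tau}-qn(\nu_{2\tau}-\nu_\tau)=\log\Big(1-\frac{\P(F)}{\P(G_\tau)}\Big)+\ngl=-\P(F)+O(\eps^{3/2}).
\]
Subtract this equation for $n=2n_0$ from twice the equation for $n=n_0$. The terms proportional to $n$ cancel. Since $u\sum_{\tau<l\le2\tau}l\varphi_l=\lambda+O(\eps/\tau)$ and $q-\binom q2=\frac12q(3-q)$, we obtain (\ref{fA}).

\medskip\noindent{\em Diffusion constant.} Take $q=1$, and put $\xi=((X_n^{(1)})^2-2Dn)/(2D\tau)$. By Lemma \ref{L:disp} we may assume $|\xi|\le CL^3$, and $\E\xi=O(L^{-37})$. Hence $\E[\xi\mid G_\tau]=O(L^{-37})$ as well. By (\ref{count}),
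\begin{equation}\label{xi}
\E[\xi\mid G_{2\tau}]-\E[\xi\mid G_\tau]=\frac{\P(F)\E[\xi\mid G_\tau]-\E[\xi;F]}{\P(G_{2\tau})}=-\sum_e\E[\xi;C(e)]+O(\eps/L).
\end{equation}

Fix a generic $e$, and let $l$ be any lag in $e$. Let $Y_-$ be the displacement before the first enlarged cell, and $Y_+$ the displacement after the second. On $C(e)$ the loop closed by the leading contact has zero displacement. Summing over the location of that contact, as in the proof of (\ref{one}), we see that
\[
|X_n-Y_--Y_+|\le CL\sqrt{Dm}\quad\text{on }C(e),
\]
outside an event of negligible probability.

By Lemma \ref{L:dec}, $Y_-$, $Y_+$ and $C(e)$ are independent up to a negligible error. Both $Y_\pm$ are symmetric. If $Y_\pm$ spans $r$ steps, we may compute its law in a path of length $r+m$. Then (\ref{second}) gives $\|Y_\pm^{(1)}\|_2=\sqrt{2Dr}+O(L\sqrt{Dm})$. The two values of $r$ add up to $n-l+O(M)$. Therefore
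\[
\E[\xi;C(e)]=\big(-l/\tau+O(L^{-3})\big)\P(C(e))+\ngl .
\]

So (\ref{xi}) equals $\tau^{-1}u\sum_{\tau<l\le2\tau}(n-l+1)\,l\varphi_l+O(\eps/L)$. By (\ref{second}) at scales $\tau$ and $2\tau$, it also equals $n(D_{2\tau}-D_\tau)/(D\tau)$, plus a term that does not depend on $n$, plus a negligible error. Subtracting the two cases $n=n_0,2n_0$ gives $D_{2\tau}-D_\tau=D(\lambda+O(\eps/L))$. With (\ref{Dcrude}) this is (\ref{fD}).

\medskip\noindent{\em Coupling constant.} Consider the two paths. Let $G_{\tau'}$ now mean that neither path has a contact with itself of lag at most $\tau'$. By (\ref{cond}) and Lemma \ref{L:dec} at scale $\tau'$,
\begin{equation}\label{urep}
u_{\tau'}(\tau')/D^2=\Q(C_{\tau'}\cap G_{\tau'})/\P(G_{\tau'})+\ngl .
\end{equation}
On $C_M\setminus(C_\tau\cap G_\tau)$ there is a contact that is not close to the leading one in $J\times J$. So Lemma \ref{L:cont}(a) and (b) give
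\begin{equation}\label{ucrude}
u_\tau(\tau)/D^2=v+O(\eps^{3/2}).
\end{equation}
The set $(C_\tau\cap G_\tau)\setminus(C_{2\tau}\cap G_{2\tau})$ is the disjoint union of
\[
F_1=(C_\tau\setminus C_{2\tau})\cap G_{2\tau},\qquad F_2=C_\tau\cap(G_\tau\setminus G_{2\tau}).
\]

Fix $i\in\{1,2\}$. We work on $C_M\supset F_i$, and let $\gamma$ be the leading contact in $J\times J$. Let $\mathcal E$ be the event that there is a contact in a generic pair for $\cR_i$, and a further contact that is close neither to it nor to $\gamma$. A contact in a generic pair is apart from $\gamma$, so $\Q(\mathcal E)\le\eps^{9/4}$ by Lemma \ref{L:cont}(c). Outside $\mathcal E$, at most one generic pair contains a leading contact. We claim that outside $\mathcal E$, and if no contact lies in a marginal pair,
\[
1_{F_i}=\sum_{e\text{ generic for }\cR_i}1_{C_M\cap C(e)} .
\]

Suppose first that $\gamma'$ is a leading contact in a generic pair. Every contact is close to $\gamma$ or to $\gamma'$. Those close to $\gamma$ do not precede it, and those close to $\gamma'$ lie deep inside $\cR_i$. So $F_i$ holds. Conversely, on $F_i$ there is a contact $\gamma''$ within distance $m$ of $\cR_i$. It must lie in a generic pair, so every contact is close to $\gamma$ or to $\gamma''$. The first of those close to $\gamma''$ is then leading, and it lies in a generic pair. This proves the claim.

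Combining the claim with (\ref{marg}) and (\ref{two}) gives
\[
\Q(F_i)=vu\sum_{(s,t)\in\cR_i}\varphi_{l(s,t)}+O(\eps^2/L).
\]
The region $\cR_1$ occupies two quadrants. The integral of $(s+t)^{-2}$ over $[0,2\tau]^2\setminus[0,\tau]^2$ is $\log2$. Hence $\Q(F_1)=2\lambda v+O(\eps^2/L)$. For $F_2$, put $\delta=\P(G_\tau\setminus G_{2\tau})=O(\eps L)$. Applying (\ref{PF}) to each path gives $\Q(F_2)=v\delta+O(\eps^2/L)$. By (\ref{urep}) and (\ref{ucrude}),
\[
\frac{u_\tau(\tau)-u_{2\tau}(2\tau)}{D^2}=\frac{\Q(F_1)+\Q(F_2)-\delta\,u_\tau(\tau)/D^2}{\P(G_{2\tau})}+\ngl=2\lambda v+O(\eps^2/L).
\]

By (\ref{ucrude}) and (\ref{Dcrude}), $\lambda_\tau=\lambda+O(\eps/L)$. This completes the proof of (\ref{fA}) and (\ref{fD}). The last display and (\ref{fD}) now give
\[
\lambda_{2\tau}=\big(\lambda_\tau-2\lambda_\tau^2+O(\eps^2/L)\big)\big(1-2\lambda_\tau+O(\eps/L)\big),
\]
which is (\ref{fl}).

\head{Part 3. Solving the recursions.} At the first step, $\tau=\tau_0$, the walk at scale $\sigma$ is free. A union bound gives $u\ge1-C\eps_0\log M=1-o(1)$. Hence $\lambda_{\tau_0}=(1+o(1))\eps_0$. By (\ref{Dcrude}) and (\ref{Acrude}), $D_{\tau_0}=(1+o(1))D_0$ and $A^{(q)}_{\tau_0}=1+o(1)$.

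As long as $\lambda_\rho/\eps_\rho\in[\frac12,2]$, the recursion (\ref{fl}) reads
\begin{equation}\label{inv}
\lambda_{2\rho}^{-1}=\lambda_\rho^{-1}+4+O(1/L_\rho).
\end{equation}
Since $\eps_{2\rho}^{-1}=\eps_\rho^{-1}+4$, it follows that $\lambda_\rho=(1+o(1))\eps_\rho$ for $\tau_0\le\rho\le2\tau$. By (\ref{fD}), $D_\rho$ is increasing in this range. Moreover,
\[
\sum_{\tau_0\le\rho'<\rho}\eps_{\rho'}\le\eps_0+\tfrac14\log(\eps_0/\eps_\rho).
\]
So (\ref{fA}) gives $A_\rho\le\eps_\rho^{-1/2}$ and $A^{(q)}_\rho\ge\eps_\rho^{\Delta^2}$. This is (R5) at $\tau$ and $2\tau$, and Proposition \ref{P:flow} is proved. \qed

Now fix $R$, and allow constants to depend on it. For $\tau=2^j$, (\ref{inv}) gives $\lambda_\tau=1/(4j)+O(j^{-1-1/10000})$. The errors in (\ref{fA}) and (\ref{fD}) are summable in $j$. Therefore there are $D_*,B_q\in(0,\infty)$, with $B_2=1$, such that
\begin{equation}\label{asym}
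D_\tau\sim D_*(\log\tau)^{1/4},\qquad A^{(q)}_\tau A_\tau^{-q/2}\sim B_q(\log\tau)^{q(2-q)/8}.
\end{equation}

\head{Part 4. Counting networks.} Constants may now depend also on $\cG$ and $(\alpha_e)$, and $o(1)$ refers to $n\to\infty$. Choose the scale $\tau\in[n,2n)$, and define $L$ and $\sigma$ as before. Then $\eps\to0$, $L\to\infty$ and $\log\sigma\sim\log n$.

Let $\Gamma$ be the subdivided graph. Call a step configuration on $\Gamma$ {\em closed} if the steps sum to zero around every cycle. Then $c_\cG(\bn)$ is $(|\cN|e^{-\nu_\sigma})^{|\bn|}$ times the weight, at memory $\sigma$, of the closed configurations without contacts. Put $\nu_\infty=\lim\nu_\rho$ and $\bar\mu=|\cN|e^{-\nu_\infty}$. By (\ref{nu}) and (\ref{nusum}), the prefactor is $(1+o(1))\bar\mu^{|\bn|}$.

Take as pieces the balls of radius $m$ around the vertices of $\cG$. There is one gap on each edge $e$. By (\ref{Z}), the weight of all configurations, closed or not, is
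\begin{equation}\label{zG}
z(\Gamma)=\prod_vA^{(q_v)}A^{-q_v/2}+\ngl .
\end{equation}
In particular $z(\Gamma)\ge\eps^C$, so the proof of Lemma \ref{L:dec} applies to $\Gamma$ whenever the pieces are stars.

We next impose closure, and insert a factor $\exp\{i\sum_v\theta_v\cdot X_v/\sqrt{2Dn}\}$ with fixed $\theta_v\in\mathbb R^4$. Given the pieces, Fourier inversion turns the sum over the gaps into
\begin{equation}\label{fourier}
\int_{[-\pi,\pi]^{4g}}\prod_ee^{ik_e\cdot y_e}\widehat K_e(k_e)\,\frac{dp}{(2\pi)^{4g}} .
\end{equation}
There is one variable $p_j$ for each cycle of a fundamental system. Each $k_e$ is a signed sum of the $p_j$ and the $\theta_v/\sqrt{2Dn}$, taken modulo $2\pi$. The vector $y_e$ is the displacement along the parts of $e$ inside the pieces. It is $O(L\sqrt{Dm})$ outside a set of negligible weight.

Replace the factors $\widehat K_e(k_e)$ by $Z_ee^{-n_eD|k_e|^2}$, one at a time. If $e$ lies on a cycle, choose a spanning tree that avoids $e$, and use the momenta of the $g$ edges outside it as integration variables. Apply (\ref{llt}) to these $g$ edges, and bound each other factor by its $Z$. If $e$ lies on no cycle, then $k_e=O((Dn)^{-1/2})$ does not depend on $p$, and we use (\ref{point}) for this factor instead. In both cases the error is
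\[
(Dn)^{-2g}\Big(o(1)\prod_eZ_e+\ngl\Big).
\]
The phases $e^{ik_e\cdot y_e}$ can then be removed with an error of the same form.

What remains is a Gaussian integral. By the matrix-tree theorem, the quadratic form $\sum_en_ek_e^2$ in one coordinate of $p$, at $\theta=0$, has determinant $\Psi_\cG(\bn)$. Summing over the pieces, we find that the closed configurations contribute
\begin{equation}\label{closed}
z(\Gamma)\,(4\pi D)^{-2g}\,\Psi_\cG(\bn)^{-2}\big(\chi(\theta)+o(1)\big),
\end{equation}
where $\chi$ is the characteristic function of the Gaussian vector in Theorem \ref{T:net}.

It remains to discard the closed configurations that have a contact. Partition $\Gamma$ into $O(L^{39})$ cells, with a central cell at each vertex of $\cG$. Fix the two cells of the contact, and form pieces from them and the central cells. Every edge of $\cG$ still contains a gap of length at least $cn$. Choose one such gap on each of the $g$ edges outside a spanning tree. Closure determines the displacements across these gaps, and we bound their kernels by $C(Dn)^{-2}(Z+\ngl)$. The other gaps join the pieces into a tree, so the argument for (\ref{forest}) applies, with one contact. Summing over the two cells, the weight in question is at most
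\[
CL^{78}\eps^{9/10}(Dn)^{-2g}z(\Gamma)=o\big((Dn)^{-2g}z(\Gamma)\big).
\]

Hence (\ref{closed}) also holds for the self-avoiding configurations. Taking $\theta=0$ and inserting (\ref{zG}) and (\ref{asym}) gives (\ref{main}) with $\bar\mu$ in place of $\mu$. The case of a single edge shows that $\bar\mu=\mu$. General $\theta$ gives the convergence in law. This proves Theorem \ref{T:net}.

For Theorem \ref{T:poly}, let $\cG$ be one vertex with a loop. Then $c_\cG(n)=2np_n$, $g=1$ and $\Psi_\cG(n)=n$, which gives the first relation. Self-avoiding walk of length $n$ is $\P_{\sigma,n}$ conditioned to have no contact. By Lemmas \ref{L:disp} and \ref{L:cont}(a), this conditioning changes $\E|X_n|^2=(8+o(1))Dn$ by $O(L^2\eps^{4/5}Dn)$. So $r_n^2\sim8D_*n(\log n)^{1/4}$, and the second relation follows. \qed

\end{document}
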